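\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Bool}{\mathsf{Bool}}
\newcommand{\Cmd}{\mathsf{Cmd}}
\newcommand{\Cont}{\mathsf{Cont}}
\newcommand{\Body}{\mathsf{Body}}
\newcommand{\Op}{\mathsf{Op}}
\newcommand{\skp}{\mathsf{skip}}
\newcommand{\fail}{\mathsf{fail}}
\newcommand{\win}{\mathsf{win}}
\newcommand{\nand}{\mathsf{nand}}
\newcommand{\mL}{\mathsf{L}}
\newcommand{\mR}{\mathsf{R}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\pgh}[1]{\medskip\noindent\textbf{#1.}}

\title{Higher-order Matching over Two Atoms is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lambda-calculus, higher-order matching, intersection types,
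inhabitation problem, undecidability}

\begin{document}

\begin{abstract}
The higher-order matching problem asks whether an equation
$t\,X=_{\beta\eta}u$ between simply typed $\lambda$-terms has a solution
$X$. It is known to be decidable when types are built from a single atom.
We prove that it is undecidable with two atoms, even for one unknown of
order six and for the fixed right-hand side $\lambda c\,d\,b.\,c\,d$. The
proof is a reduction from an inhabitation problem for idempotent
intersection types.
\end{abstract}

\maketitle

\section{Introduction}

A program can be specified by a type that it must have, or by an equation
that it must satisfy. In the $\lambda$-calculus, synthesis from the first
kind of specification is the \emph{inhabitation problem}. Synthesis from the
second kind is the \emph{higher-order matching problem}: given closed simply
typed terms $t$ and $u$, find a closed term $X$ such that
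$t\,X=_{\beta\eta}u$.

For intersection types, decidability depends on idempotency. Inhabitation is
undecidable when intersection is idempotent~\cite{Urz99}, and Bucciarelli,
Kesner and Ronchi Della Rocca~\cite{BKR} proved it decidable when
intersection is not idempotent. A non-idempotent type counts the uses of
variables, and this bounds the size of the candidates to be searched. An
equation lies between the two kinds of types. Like a non-idempotent type, it
prescribes a finite result. Like an idempotent type, it does not say how
often $X$ uses its arguments, since most of these uses may leave no trace in
$u$.

Huet asked in 1976 whether matching is decidable~\cite{Huet}.
Stirling~\cite{Sti} proved that it is, for types built from a single atom.
His theorem is often quoted without this restriction, but the case of
several atoms is recorded as an open problem in the TLCA
list~\cite[Problem~21]{TLCA}.

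In this paper we answer that question in the negative. Let $o$ and $\iota$
be two atoms. We prove that it is undecidable, given $t$, whether the
equation
\[
 t\,X\;=_{\beta\eta}\;
 \lambda c^{\iota\to o}\,d^{\iota}\,b^{\iota}.\;c\,d
\]
has a solution. The unknown has order six, and it makes no difference
whether solutions may contain constants.

The proof exploits the fact that reduction preserves types. A computation
leading to $c\,d$ has two stages. The first takes place at type $o$ and
builds a term of type $\iota$ without running it. The second runs that term.
We give $X$ operations that can be called only in the first stage, on data
that can be inspected only in the second. When an operation is called, the
continuations of the second stage are not yet available. Hence $X$ cannot
hide a jump in an argument in order to observe or to interrupt the
operation. Once jumps are excluded, finitely many tests force the arguments
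to behave as plain variables. The data are then abstract for $X$, and a
solution yields an inhabitant of an idempotent intersection type.

We then consider two variants. Undecidability persists when the right-hand
side is a fixed first-order term, all of whose constants may occur in the
solution. On the other hand, matching with constants is decidable over any
number of atoms if the right-hand side never passes from one atom to another.
The single change of atom in $c\,d$ is therefore necessary.

\pgh{Interest of the problem}
Matching is the basic step of higher-order rewriting and of the application
of a lemma in a proof assistant. The signatures used there normally have
several sorts, and our result shows that no complete decision procedure
exists for them in general. It also shows that the usual simplification of
working with one atom can change the answer to a natural decision problem.

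\pgh{Related work}
Higher-order unification is undecidable from order two~\cite{Gol}. Matching
was proved decidable at order three by Dowek~\cite{Dow}, at order four by
Padovani~\cite{Pad00}, and at all orders over one atom by
Stirling~\cite{Sti}. Padovani also settled the case in which the right-hand
sides are constants of atomic type~\cite{Pad96}.

The closest negative result is Loader's theorem that matching modulo $\beta$
alone is undecidable~\cite{Loa03}; Dudenhefner~\cite{Dud} has given a
simpler, mechanized proof. These proofs restrict the shape of a solution by
an equation that is sensitive to $\eta$-expansion, which is impossible
modulo $\beta\eta$. The idea of controlling a candidate by finitely many
semantic tests comes from Loader's proof that finitary PCF is
undecidable~\cite{LoaPCF}. His theorem also suggests that the absence of
control operators is what one should enforce. We do not use it as a lemma.
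The new ingredient here is the use of a second atom to exclude jumps. Our
tests then rest on the classical fact that a Boolean function commuting with
$\nand$ is a projection.

\pgh{Intersection types and matching}
Statman~\cite{Sta} reduced matching to $\lambda$-definability in finite
models. The latter is undecidable~\cite{LoaDef}, and is equivalent to
inhabitation for idempotent intersection types~\cite{SMGB}. Our reduction
goes in the opposite direction. Its source is a small fragment of the
inhabitation problem, whose undecidability we prove for completeness. The
encoding, in which bound variables mark adjacent cells of a tape, is adapted
from Urzyczyn~\cite{Urz09} and is also used in~\cite{Dud}.

\pgh{Organization of the paper}
Section~\ref{s:prelim} fixes the notation. Section~\ref{s:inhab} presents
the inhabitation problem that we start from. Section~\ref{s:match} reduces
it to matching over two atoms. Section~\ref{s:variants} treats the two
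variants, and Section~\ref{s:concl} concludes.

\section{Preliminaries}\label{s:prelim}

\pgh{Simple types}
Every simple type has the form $A_1\to\dots\to A_k\to\gamma$, where $\gamma$
is an atom, called its \emph{target}. An atom has order $1$, and for $k>0$
the order of this type is one plus the maximal order of the $A_i$. We write
$A^N\to A'$ for $A\to\dots\to A\to A'$, with $N$ copies of $A$.

\pgh{Terms}
Terms are built from typed variables and typed constants by abstraction and
application. There are constants of every type, and a term is \emph{pure} if
it contains none. From now on, $=$ between terms denotes
$\beta\eta$-conversion. It is preserved by substitution of terms for free
variables or for constants. Every term is convertible to a unique \emph{long
normal form} $\lambda\bar x.\,h\,M_1\dots M_k$, where the head $h$ is a
variable or a constant, $h\,M_1\dots M_k$ has atomic type, and the $M_i$ are
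long normal forms. Bars denote sequences, and bound variables are renamed to
avoid capture.

\pgh{The matching problem}
An \emph{instance} is a pair of closed pure terms $t:A\to A'$ and $u:A'$.
Its \emph{order} is that of $A$. A \emph{solution} is a closed term $X:A$
such that $t\,X=u$. Solutions may contain constants, unless we say that they
are pure. The following result is used only in Section~\ref{s:homog}.

\begin{thm}[Stirling~\cite{Sti}]\label{t:stirling}
For types built from a single atom, it is decidable whether an instance has
a solution.
\end{thm}

\pgh{Intersection types}
Strict idempotent intersection types~\cite{Bak} are atoms or arrows
$\mathcal A\to\sigma$, where $\mathcal A$ is a finite set of types. They are
assigned to untyped terms by the rules
\[
\frac{\sigma\in\Gamma(x)}{\Gamma\vdash x:\sigma}
\qquad
\frac{\Gamma,x:\mathcal A\vdash M:\sigma}
     {\Gamma\vdash\lambda x.M:\mathcal A\to\sigma}
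\qquad
\frac{\Gamma\vdash M:\mathcal A\to\sigma\quad
      (\Gamma\vdash M':\sigma')_{\sigma'\in\mathcal A}}
     {\Gamma\vdash M\,M':\sigma}.
\]

\pgh{Rewriting}
A \emph{rewriting system} consists of a finite alphabet $\Sigma$, two
letters $s,\square\in\Sigma$, and finitely many rules
$\gamma\delta\to\gamma'\delta'$ between words of length two. It acts on
infinite words $w:\mathbb N\to\Sigma$, by applying a rule to two adjacent
cells $j,j+1$. The system is \emph{erasing} if $s\square\square\cdots$
rewrites to $\square\square\square\cdots$ in finitely many steps.

\begin{lem}\label{l:erasing}
The set of erasing systems is $\Sigma^0_1$-complete.
\end{lem}

\begin{proof}
The set is clearly recursively enumerable. Consider deterministic Turing
machines started at the left end of a blank one-way infinite tape. We may
assume that they move at every step, never leave the tape, and stop only in
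a state $q_f$, after making the whole tape blank. Their halting problem is
$\Sigma^0_1$-complete. Take as letters the tape symbols and the pairs
$(q,\gamma)$ of a state and a symbol, and let $s=(q_0,\square)$. A right
move gives the rules $(q,\gamma)\,\delta\to\gamma'\,(q',\delta)$, and a left
move gives the rules $\delta\,(q,\gamma)\to(q',\delta)\,\gamma'$, for all
tape symbols $\delta$. Add $(q_f,\square)\,\square\to\square\,\square$. The
reachable words are the configurations of the run, followed by the blank
word exactly when the machine stops.
\end{proof}

\section{An undecidable inhabitation problem}\label{s:inhab}

We consider programs that handle finite data without inspecting them. Each
step passes two variables to a given operation, which checks their values
and binds a new variable. The new variable may take several values, and the
rest of the program must work for all of them.

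\begin{defi}\label{d:table}\leavevmode
\begin{enumerate}
\item A \emph{table system} $\Theta=(V,I,\rho_0,\dots,\rho_m)$ consists of a
finite set $V$ of values, a nonempty set $I\subseteq V$, and partial maps
$\rho_i$ from $V\times V$ to the set of subsets of $V$.
\item A \emph{program} is a sequence of triples
$(i_p,q_p,q'_p)_{1\le p\le\ell}$, with $\ell\ge1$, $0\le i_p\le m$ and
$0\le q_p,q'_p<p$, such that $i_p=0$ if and only if $p=\ell$.
\item Its sets of \emph{valuations} $H_p\subseteq V^{p+1}$ are given by
$H_0=I$ and
\[
H_p=\{(v_0,\dots,v_p)\mid (v_0,\dots,v_{p-1})\in H_{p-1},\
       v_p\in\rho_{i_p}(v_{q_p},v_{q'_p})\}.
\]
\item The program is \emph{valid} for $\Theta$ if
$\rho_{i_p}(v_{q_p},v_{q'_p})$ is defined for all $1\le p\le\ell$ and all
$(v_0,\dots,v_{p-1})\in H_{p-1}$.
\end{enumerate}
\end{defi}

Finding a valid program is an inhabitation problem. Read the program as the
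term $\lambda z_0.P_1$, where
\[
P_p:=x_{i_p}\,z_{q_p}\,z_{q'_p}\,(\lambda z_p.P_{p+1})\quad(p<\ell),
\qquad P_\ell:=x_0\,z_{q_\ell}\,z_{q'_\ell}.
\]
Take the values and a symbol $*$ as atoms. For each $(v,v')$ in the domain
of $\rho_i$, let $\Gamma(x_i)$ contain the type
\[
\{v\}\to\{v'\}\to\{\,\{v''\}\to *\mid v''\in\rho_i(v,v')\,\}\to *
\]
if $i>0$, and the type $\{v\}\to\{v'\}\to *$ if $i=0$. The typing rules then
say that the program is valid if and only if
$\Gamma\vdash\lambda z_0.P_1:\{v\}\to *$ for all $v\in I$. Idempotency allows
each $x_i$ to be used any number of times. A non-idempotent environment
would fix these numbers, and the algorithm of~\cite{BKR} would apply.

We now associate a table system with a rewriting system. Let
$V=\Sigma\uplus\{<,\mL,\mR,>\}$ and $I=\{\mL,\mR,>\}$. The tables are as
follows, and are undefined elsewhere.
\begin{itemize}
\item \emph{Stop}: $\rho_0(\square,\square)=\emptyset$.
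\item \emph{Shift}: $\rho_1({<},{<})=\rho_1(\mL,\mL)=\{<\}$,
$\rho_1(\mR,\mR)=\{\mL\}$ and $\rho_1({>},{>})=\{\mR,>\}$.
\item \emph{Start}: $\rho_2(\mL,\mL)=\{s\}$ and
$\rho_2(\mR,\mR)=\rho_2({>},{>})=\{\square\}$.
\item \emph{Rewrite}: each rule $\gamma\delta\to\gamma'\delta'$ has its own
table $\rho_i$, with $\rho_i(\mL,\gamma)=\{\gamma'\}$,
$\rho_i(\mR,\delta)=\{\delta'\}$, and $\rho_i({<},v)=\rho_i({>},v)=\{v\}$
for all $v\in\Sigma$.
\end{itemize}
The \emph{marker} $\mu_j:\mathbb N\to V$ has value $<$ before cell $j$,
value $\mL$ at $j$, value $\mR$ at $j+1$, and value $>$ afterwards.

\begin{exa}
After the steps $(1,0,0)$ and $(1,1,1)$, the valuations are the columns of
the following array. Its rows list the first values of $\mu_0,\mu_1,\mu_2$.
\[
\begin{array}{c|ccccc}
z_0&\mL&\mR&>&>&>\\
z_1&<&\mL&\mR&>&>\\
z_2&<&<&\mL&\mR&>
\end{array}
\]
\end{exa}

\begin{thm}\label{t:tables}
This table system has a valid program if and only if the rewriting system is
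erasing. Hence the existence of a valid program is $\Sigma^0_1$-hard.
\end{thm}

\begin{proof}
Note first that $\mu_{j+1}(\nu)\in\rho_1(\mu_j(\nu),\mu_j(\nu))$ for all
$j,\nu\in\mathbb N$.

Suppose that a valid program is given. We construct maps
$f_0,\dots,f_{\ell-1}:\mathbb N\to V$, each of which is a marker or a word
reachable from $s\square\square\cdots$, such that
$(f_0(\nu),\dots,f_p(\nu))\in H_p$ for all $\nu$ and all $p<\ell$. Put
$f_0=\mu_0$. At step $p$, let $f=f_{q_p}$ and $f'=f_{q'_p}$. By validity,
$\rho_{i_p}(f(\nu),f'(\nu))$ is defined for every $\nu$.
\begin{itemize}
\item For Shift, this forces $f=f'=\mu_j$ for some $j$. Put $f_p=\mu_{j+1}$.
\item For Start, it forces $f=f'=\mu_0$, since $<$ is excluded. Put
$f_p=s\square\square\cdots$.
\item For Rewrite, $f$ is a marker $\mu_j$, and $f'$ is a reachable word
with $\gamma\delta$ in cells $j,j+1$. Let $f_p$ be the result of applying
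the rule there.
\item For Stop, which is the last step, $f$ is the blank word. So the blank
word is reachable.
\end{itemize}

Conversely, suppose that the blank word is reached by applying rules at
positions $j\le h$. Begin with the $h$ steps $(1,p-1,p-1)$, for
$1\le p\le h$. For $p\le h$ we have
\[
H_p=\{(\mu_0(\nu),\dots,\mu_p(\nu))\mid\nu\in\mathbb N\},
\]
by induction on $p$. Indeed, the tuple of a cell $\nu\le p+1$ has exactly
one extension. The tuple $({>},\dots,{>})$ has two, which are those of the
cells $\nu=p+2$ and $\nu>p+2$.

Continue with the step $(2,0,0)$. Then, for each application of a rule at
position $j$, take the step $(i,j,p-1)$, where $\rho_i$ is the table of the
rule and $p$ is the number of the step. These tables are single-valued. So
each of these steps is defined on all valuations, and extends the tuple of
cell $\nu$ by the letter of the current word at $\nu$. The last word is
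blank, and the step $(0,\ell-1,\ell-1)$ completes a valid program.
\end{proof}

\section{Matching over two atoms}\label{s:match}

Fix a table system $\Theta=(V,I,\rho_0,\dots,\rho_m)$. After renaming the
values, we may assume that $V\subseteq\{0,1\}^N$ with $N\ge3$. We use the
following types, whose orders are shown on the right.
\[
\begin{array}{lcll}
\Cmd  &:=& \iota\to\iota & 2\\
\Bool &:=& \iota\to\iota\to\iota & 2\\
\Cont &:=& \Cmd\to o & 3\\
\Body &:=& \Bool^N\to\Cont\to o & 4\\
\Op   &:=& \Bool^N\to\Bool^N\to\Body\to\Cont\to o\qquad & 5\\
A     &:=& \Op^{m+1}\to\Body & 6
\end{array}
\]
The unknown will have type $A$. Fix variables $c:\iota\to o$ and
$d,b:\iota$. Reaching $d$ will mean success, and reaching $b$ failure. Put
\[
\begin{array}{lll}
0:=\lambda e_0e_1.e_0,\quad & 1:=\lambda e_0e_1.e_1,\quad &
\bot:=\lambda e_0e_1.b,\\
\skp:=\lambda e.e, & \fail:=\lambda e.b, & \win:=\lambda e.d.
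\end{array}
\]
Let $W=\{0,1,\bot\}^N$. A vector $a\in W$ is identified with a sequence of
$N$ terms of type $\Bool$, and $a[j]$ is its $j$-th component. Enumerate $W$
as $a_1,\dots,a_n$, in such a way that $a_1=(\bot,\dots,\bot)$.

\subsection{The key role of the second atom}

An \emph{operator} is a term $g$ of type
$\Bool^N\to\Bool^N\to\Cmd^n\to\Cmd$. It has a direct form $g^\iota$ and a
continuation-passing form $g^o$, the latter of type $\Op$:
\begin{align*}
g^\iota&:=\lambda\bar y\,\bar y'f.\;
   g\,\bar y\,\bar y'\,(f\,a_1)\dots(f\,a_n),\\
g^o&:=\lambda\bar y\,\bar y'f\,k.\;
   f\,a_1\,\bigl(\lambda r_1.\,\dots\,f\,a_n\,
   (\lambda r_n.\,k\,(g\,\bar y\,\bar y'\,r_1\dots r_n))\dots\bigr).
\end{align*}
Only the second form will be given to the unknown. If $k'$ is not free in
$S$ or in $M$, then $\beta$-reduction gives
\begin{align}
g^o\,\bar Y\,\bar Y'\,(\lambda\bar z\,k'.\,k'\,S)\,Q
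  &=Q\,\bigl(g^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S)\bigr),
  \label{e:return}\\
g^o\,\bar Y\,\bar Y'\,(\lambda\bar z\,k'.\,M)\,Q
  &=M[a_1/\bar z].\label{e:escape}
\end{align}
The second equation explains the choice of $a_1$: a body that does not
return receives no useful data.

Let $g_0,\dots,g_m$ be variables of the type of operators. Below, $z$ ranges
over variables of type $\Bool$, $r$ over variables of type $\Cmd$, and
$e,e_0,e_1$ over variables of type $\iota$ other than $b$ and $d$.

\begin{defi}\label{d:confined}
\emph{Confined} commands $S$, Booleans $Y$ and calls $C$ are generated by
the grammar
\[
\begin{array}{ll}
S::=\lambda e.E\qquad\quad &
C::=r\ \mid\ g_i^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S)\\[2pt]
Y::=\lambda e_0e_1.E &
E::=e\ \mid\ b\ \mid\ z\,E\,E\ \mid\ C\,E
\end{array}
\]
under the following condition: $b$ is the only variable of type $\iota$ that
may occur free in an $S$, a $Y$ or a $C$. The sequences $\bar Y$, $\bar Y'$
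and $\bar z$ have length $N$.
\end{defi}

The condition says that a call cannot jump to an exit of the term in which
it occurs. Confined terms are closed under substitution of a confined call
for $r$. Up to conversion they are also closed under substitution of $\bot$
for $z$, since $\bot\,E\,E'=b$.

Fix variables $x_0,\dots,x_m:\Op$ and $\omega:o$, and write $M^\circ$ for
$M[g_0^o/x_0,\dots,g_m^o/x_m]$.

\begin{lem}[Confinement]\label{l:confine}
Let $M:o$ be a pure long normal form. Suppose that each of its free
variables is one of $x_0,\dots,x_m,b,\omega$, or has type $\Bool$, $\Cmd$ or
$\Cont$. Then one of the following holds.
\begin{enumerate}
\item $M^\circ=\omega$.
\item $M^\circ=k\,S$, where $k:\Cont$ is a free variable of $M$ and $S$ is a
confined command. The free variables of $S$ are among $b,g_0,\dots,g_m$ and
the free variables of $M$ of type $\Bool$ or $\Cmd$.
\end{enumerate}
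\end{lem}

\begin{proof}
First consider a pure long normal form of type $\Cmd$ or $\Bool$ over such
variables. Its body has type $\iota$, so its head has target $\iota$. That
head has type $\iota$, $\Cmd$ or $\Bool$, and its arguments again have type
$\iota$. Hence the term contains no $x_i$, no $\omega$ and no variable of
type $\Cont$. Its only possible free variable of type $\iota$ is $b$, so it
is confined.

We now use induction on $M$, whose head has target $o$. If $M$ is $\omega$
or $k\,S$, the claim follows from the previous paragraph. Otherwise $M$ is
\[
x_i\,\bar Y\,\bar Y'\,(\lambda\bar z\,k'.M_1)\,(\lambda r.M_2),
\]
where $\bar Y$ and $\bar Y'$ are confined. No variable of type $\iota$ is
bound on the way to $M_1$ and $M_2$, so the induction hypothesis applies to
both. There are three cases.
\begin{itemize}
\item If $M_1^\circ=\omega$, then $M^\circ=\omega$ by~\eqref{e:escape}.
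\item If $M_1^\circ=k\,S_1$ with $k$ different from $k'$, then
$M^\circ=k\,S_1[a_1/\bar z]$ by~\eqref{e:escape}.
\item If $M_1^\circ=k'\,S_1$, then $M^\circ=M_2^\circ[C/r]$
by~\eqref{e:return}, where $C$ is the confined call
$g_i^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S_1)$. According to the two
alternatives for $M_2^\circ$, this term is $\omega$ or $k\,S_2[C/r]$.
\end{itemize}
In each case the condition on free variables is inherited.
\end{proof}

\subsection{The matching instance}

In the rest of this section, confined terms have no free variable of type
$\Cmd$. All their calls are therefore of the form
$g_i^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S)$.

For a nonempty set $J\subseteq\{1,\dots,N\}$, let $W_J$ be the set of the
$a\in W$ such that $a[j]\ne\bot$ exactly for $j\in J$. A \emph{test} is a
table system $T=(V_T,I_T,\tau_0,\dots,\tau_m)$ with $V_T\subseteq W_J$ for
some such $J$. In particular $\Theta$ is a test, with $J=\{1,\dots,N\}$.

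A test determines the operators
\[
g_i^T:=\lambda\bar y\,\bar y'\,r_1\dots r_n\,e.\;E_i .
\]
Here $E_i$ is the complete binary decision tree that queries all the $y_j$
and $y'_j$ with $j\in J$, in some fixed order, a query of $y$ being a term
$y\,E\,E'$. The leaves of $E_i$ correspond to the pairs
$(a,a')\in W_J\times W_J$. The leaf of $(a,a')$ is $b$ if $\tau_i(a,a')$ is
undefined. It is $r_{j_1}(\dots(r_{j_s}\,e)\dots)$ if
$\tau_i(a,a')=\{a_{j_1},\dots,a_{j_s}\}$.

Let $M$ be a confined term, and let $\eta$ assign elements of $\{0,1,\bot\}$
to its free variables of type $\Bool$. We write $\sem M^T_\eta$ for the long
normal form obtained after substituting $g_i^T$ for each $g_i$ and $\eta(z)$
for each $z$. Its only possible free variable is $b$. Thus the value of a
command or of a call is $\skp$ or $\fail$, and the value of a Boolean is
$0$, $1$ or $\bot$. For a sequence $\bar Y$, let
$\sem{\bar Y}^T_\eta\in W$ be the vector whose $j$-th component is
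$\sem{Y_j}^T_\eta$ if $j\in J$, and $\bot$ otherwise.

Every confined command has the form
$\lambda e.\,C_1(\dots(C_s\,E)\dots)$, where $s\ge0$ and $E$ is $e$, $b$ or
$z\,E'\,E''$. We call $C_1,\dots,C_s$ its \emph{leading calls}. For a
confined Boolean $Y$, let $Y^-$ be obtained by repeatedly replacing $C\,E$
by $E$ until no call remains. It is a decision tree, and its value
$\sem{Y^-}_\eta$ does not depend on the test.

\begin{lem}\label{l:eval}
Let $T$ be a test.
\begin{enumerate}
\item\label{i:call} The call $g_i^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S)$
has value $\skp$ under $\eta$ if and only if the set
$\tau_i(\sem{\bar Y}^T_\eta,\sem{\bar Y'}^T_\eta)$ is defined and
$\sem S^T_{\eta,\bar z\mapsto a}=\skp$ for every $a$ in it.
\item\label{i:lead} If $\sem S^T_\eta=\skp$, then $\sem C^T_\eta=\skp$ for
every leading call $C$ of $S$.
\item\label{i:erase} $\sem Y^T_\eta$ is either $\bot$ or $\sem{Y^-}_\eta$.
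\item\label{i:mono} If $\sem{Y^-}_\eta\ne\bot$, this value is unchanged when
some values $\bot$ of $\eta$ are replaced by bits.
\end{enumerate}
\end{lem}

\begin{proof}
For~(\ref{i:call}), if a queried Boolean has value $\bot$, then $E_i$
reduces to $b$. In that case one of the two vectors is outside $W_J$, so
$\tau_i$ is undefined. Otherwise $E_i$ reduces to the leaf of the two
vectors. A composition of copies of $\skp$ and $\fail$ is $\skp$ exactly
when all its members are.

Points~(\ref{i:lead}) and~(\ref{i:erase}) hold because every call has value
$\skp$ or $\fail$, so that $C\,E$ evaluates either as $E$ or to $b$. For
(\ref{i:mono}), an evaluation of $Y^-$ that does not end in $b$ queries only
variables whose value is a bit.
\end{proof}

For a nonempty set $D\subseteq W_J$, the \emph{audit} of $D$ is the test
with $V_T=I_T=D$ and $\tau_i(a,a')=D$ for all $i$ and all $a,a'\in D$. Every
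program is valid for an audit, so audits serve only to reject terms that do
not behave as programs. Let $\mathcal T$ consist of $\Theta$ and the audits
of the following $N+2$ sets, where $\nand(x,y)=\neg(x\wedge y)$:
\begin{align*}
D_j&:=W_{\{j\}}\qquad(1\le j\le N),\\
D_=&:=\{(0,\dots,0),\,(1,\dots,1)\},\\
D_{\nand}&:=\{a\in W_{\{1,2,3\}}\mid a[3]=\nand(a[1],a[2])\}.
\end{align*}

One more family of operators checks that $x_0$ is reached:
\[
g_0^\sharp:=\lambda\bar y\,\bar y'\,r_1\dots r_n.\,\win,
\qquad
g_i^\sharp:=\lambda\bar y\,\bar y'\,r_1\dots r_n.\,r_1\quad(i>0).
\]
Let $\sem M^\sharp$ be the long normal form of a confined term $M$ after
substituting $g_i^\sharp$ for each $g_i$ and $\bot$ for all its free
variables of type $\Bool$. The value of a command or of a call is now
$\skp$, $\fail$ or $\win$. Since $a_1=(\bot,\dots,\bot)$, we have
\begin{equation}\label{e:sharp}
\sem{g_i^\iota\,\bar Y\,\bar Y'\,(\lambda\bar z.S)}^\sharp=
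\begin{cases}\win&\text{if }i=0,\\ \sem S^\sharp&\text{if }i>0.\end{cases}
\end{equation}

We can now write the equation. Let $G^T$ be the sequence
$(g_0^T)^o\dots(g_m^T)^o$, and define $G^\sharp$ likewise. List the pairs
$(T,v)$ with $T\in\mathcal T$ and $v\in I_T$ as $(T_1,v_1),\dots,(T_h,v_h)$.
Put
\begin{align*}
t_0[X]:={}&X\,G^{T_1}\,v_1\,\bigl(\lambda r_1.\;\dots\;
        X\,G^{T_h}\,v_h\,\bigl(\lambda r_h.\\
      &\qquad X\,G^\sharp\,a_1\,
        (\lambda r.\;c\,(r_1(\dots(r_h\,(r\,b))\dots)))\bigr)\dots\bigr),\\
t:={}&\lambda X\,c\,d\,b.\;t_0[X],\qquad\qquad
u:=\lambda c\,d\,b.\;c\,d .
\end{align*}
The terms $t$ and $u$ are closed and pure, and $t$ is computable from
$\Theta$. A closed term $X$ is a solution if and only if $t_0[X]=c\,d$.

\begin{defi}
Let $S$ be a confined command whose free variables of type $\Bool$ are among
a sequence $\bar z_0$ of length $N$. It \emph{passes} if
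$\sem S^\sharp=\win$, and $\sem S^T_{\bar z_0\mapsto v}=\skp$ for all
$T\in\mathcal T$ and $v\in I_T$.
\end{defi}

\begin{lem}\label{l:equation}
Let $X=\lambda x_0\dots x_m\,\bar z_0\,k_0.\,M$ be a term of type $A$ whose
free variables are among $b,\omega$. Suppose that $M^\circ=k_0\,S$, where
$S$ is a confined command with free variables among
$\bar z_0,b,g_0,\dots,g_m$. Then $t_0[X]=c\,d$ if and only if $S$ passes.
\end{lem}

\begin{proof}
Substituting in $M^\circ=k_0\,S$ gives
$X\,G^T\,v\,Q=Q\,\sem S^T_{\bar z_0\mapsto v}$ and
$X\,G^\sharp\,a_1\,Q=Q\,\sem S^\sharp$, for every $Q:\Cont$. Hence
\[
t_0[X]=c\,\bigl(R_1(\dots(R_h\,(\sem S^\sharp\,b))\dots)\bigr),
\qquad\text{where }R_j:=\sem S^{T_j}_{\bar z_0\mapsto v_j}.
\]
Each $R_j$ is $\skp$ or $\fail$. So the argument of $c$ is $d$ exactly when
all the $R_j$ are $\skp$ and $\sem S^\sharp=\win$.
\end{proof}

\subsection{Soundness and completeness}

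We identify a tuple $\eta\in W^p$ with an assignment to the variables
$\bar z_0,\dots,\bar z_{p-1}$. We write $\eta[j]\in\{0,1,\bot\}^p$ for the
tuple of the $j$-th components. The next lemma shows that the audits make
the data abstract.

\begin{lem}[Projection]\label{l:proj}
Let $p\ge1$, and let $\bar Y$ be a sequence of $N$ confined Booleans whose
free variables of type $\Bool$ are among $\bar z_0,\dots,\bar z_{p-1}$.
Suppose that $\sem{\bar Y}^T_\eta\in D$ whenever $T\in\mathcal T$ is the
audit of $D$ and $\eta\in D^p$. Then there is $q<p$ such that, for all
$\eta=(v_0,\dots,v_{p-1})\in V^p$,
\[
\sem{\bar Y}^\Theta_\eta\in V\quad\text{implies}\quad
\sem{\bar Y}^\Theta_\eta=v_q .
\]
\end{lem}

\begin{proof}
Fix $j$. For $x\in\{0,1\}^p$, let $\eta_x$ be the element of $D_j^{\,p}$
with $\eta_x[j]=x$. In the audit of $D_j$, the value of $Y_j$ under $\eta_x$
is a bit. By Lemma~\ref{l:eval}(\ref{i:erase}) that bit is
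$\sem{Y_j^-}_{\eta_x}$, and we call it $f_j(x)$. By points~(\ref{i:erase})
and~(\ref{i:mono}) of the same lemma, for every test $T$ and every
$\eta\in W^p$ with $\eta[j]\in\{0,1\}^p$,
\begin{equation}\label{e:local}
\sem{Y_j}^T_\eta\in\{\bot,\ f_j(\eta[j])\}.
\end{equation}

Next use the audit of $D_=$, with $\eta[j]=x$ for all $j$.
By~\eqref{e:local} it gives $f_1(x)=\dots=f_N(x)$. So all the $f_j$ are the
same function $f$.

Finally use the audit of $D_{\nand}$, with $\eta[1]=x$, $\eta[2]=y$ and
$\eta[3]=\nand(x,y)$, computed componentwise. It gives
\[
f(\nand(x,y))=\nand(f(x),f(y))\qquad\text{for all }x,y\in\{0,1\}^p.
\]
Every Boolean operation is definable from $\nand$, so $f$ is a homomorphism
of Boolean algebras from $\{0,1\}^p$ to $\{0,1\}$. The $p$ unit vectors are
pairwise disjoint and their join is the top element. Hence exactly one of
them, say that of index $q$, is mapped to $1$, and $f(x)=x_q$ for all $x$.

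If $\sem{\bar Y}^\Theta_\eta\in V$, none of its components is $\bot$.
By~\eqref{e:local}, its $j$-th component is then $f(\eta[j])=v_q[j]$.
\end{proof}

\begin{thm}[Soundness and completeness of the reduction]\label{t:main}
\leavevmode
\begin{enumerate}
\item If $t\,X=u$ has a solution, then $\Theta$ has a valid program.
\item If $\Theta$ has a valid program, then $t\,X=u$ has a pure solution.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $X$ be a solution, so that $t_0[X]=c\,d$. In $X$, replace every
constant of target $\iota$ by a term $\lambda\bar x.b$, and every constant
of target $o$ by a term $\lambda\bar x.\omega$. The equation
$t_0[X]=c\,d$ still holds. Let
$\lambda x_0\dots x_m\,\bar z_0\,k_0.\,M$ be the long normal form of the new
term. It is pure, even if the calculus has further atoms, because all its
heads have target $o$ or $\iota$.

Apply Lemma~\ref{l:confine} to $M$. If $M^\circ=\omega$, then
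$t_0[X]=\omega$, which is false. Hence $M^\circ=k_0\,S_0$ for a confined
command $S_0$, and $S_0$ passes by Lemma~\ref{l:equation}. We extract a
program from $S_0$ in three steps.

\smallskip\noindent\emph{The sequence of calls.}
Let $S=\lambda e.\,C_1(\dots(C_s\,E)\dots)$ be a confined command with
$\sem S^\sharp=\win$, displayed with its leading calls. When all the
variables of type $\Bool$ are $\bot$, the term $E$ reduces to $e$ or to $b$.
Therefore some leading call has value $\win$. By~\eqref{e:sharp}, either its
index is $0$, or its body is a smaller command with value $\win$. Starting
from $S_0$ and iterating, we obtain calls
\[
C_p=g_{i_p}^\iota\,\bar Y_p\,\bar Y'_p\,(\lambda\bar z_p.S_p)
\qquad(1\le p\le\ell)
\]
such that $C_p$ is a leading call of $S_{p-1}$, and $i_p=0$ if and only if
$p=\ell$. The free variables of type $\Bool$ of $C_p$ are among
$\bar z_0,\dots,\bar z_{p-1}$.

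\smallskip\noindent\emph{These calls succeed in every test.}
For $T\in\mathcal T$, with tables $\tau_i$, put $H^T_0=I_T$ and
\[
H^T_p=\bigl\{(\eta,a)\bigm|\eta\in H^T_{p-1},\
a\in\tau_{i_p}(\sem{\bar Y_p}^T_\eta,\sem{\bar Y'_p}^T_\eta)\bigr\}.
\]
We claim that $\sem{S_p}^T_\eta=\skp$ for all $\eta\in H^T_p$. For $p=0$
this holds because $S_0$ passes. Assume the claim for $p-1$, and let
$\eta\in H^T_{p-1}$. Then $\sem{C_p}^T_\eta=\skp$ by
Lemma~\ref{l:eval}(\ref{i:lead}). Lemma~\ref{l:eval}(\ref{i:call}) now gives
the claim for $p$, and also shows that
\begin{equation}\label{e:defined}
\tau_{i_p}(\sem{\bar Y_p}^T_\eta,\sem{\bar Y'_p}^T_\eta)
\text{ is defined for all }\eta\in H^T_{p-1}.
\end{equation}

\smallskip\noindent\emph{Their arguments behave as variables.}
Let $T$ be the audit of $D$. By~\eqref{e:defined} and induction on $p$, we
have $H^T_{p-1}=D^p$, and the values of $\bar Y_p$ and $\bar Y'_p$ belong to
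$D$ under every $\eta\in D^p$. So Lemma~\ref{l:proj} applies to $\bar Y_p$
and to $\bar Y'_p$, and gives indices $q_p,q'_p<p$.

Now take $T=\Theta$ and $\eta=(v_0,\dots,v_{p-1})\in H^\Theta_{p-1}$.
By~\eqref{e:defined}, the values of $\bar Y_p$ and $\bar Y'_p$ belong to
$V$. They are therefore $v_{q_p}$ and $v_{q'_p}$. It follows, by induction
on $p$, that $H^\Theta_p$ is the set of valuations $H_p$ of the program
$(i_p,q_p,q'_p)_{1\le p\le\ell}$. Then~\eqref{e:defined} says that this
program is valid.

\medskip
(2) Let $(i_p,q_p,q'_p)_{1\le p\le\ell}$ be valid for $\Theta$. It is valid
for the audits too, hence for every $T\in\mathcal T$. Define
$M_\ell:=k_\ell\,\skp$ and $S_\ell:=\skp$, and for $1\le p\le\ell$,
\begin{align*}
M_{p-1}&:=x_{i_p}\,\bar z_{q_p}\,\bar z_{q'_p}\,
          (\lambda\bar z_p\,k_p.\,M_p)\,k_{p-1},\\
S_{p-1}&:=\lambda e.\;g_{i_p}^\iota\,\bar z_{q_p}\,\bar z_{q'_p}\,
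          (\lambda\bar z_p.\,S_p)\,e .
\end{align*}
A variable $z$ used as an argument stands here for
$\lambda e_0e_1.\,z\,e_0\,e_1$, so the $S_p$ are confined. Let
$X:=\lambda x_0\dots x_m\,\bar z_0\,k_0.\,M_0$. By~\eqref{e:return} and
downward induction, $M_p^\circ=k_p\,S_p$ for all $p$.

Let $T\in\mathcal T$. By validity, Lemma~\ref{l:eval}(\ref{i:call}) and
downward induction, $\sem{S_p}^T_\eta=\skp$ for every valuation
$\eta\in H_p$ of the program in $T$. By~\eqref{e:sharp}, we also have
$\sem{S_0}^\sharp=\dots=\sem{S_{\ell-1}}^\sharp=\win$. So $S_0$ passes, and
the pure closed term $X$ is a solution by Lemma~\ref{l:equation}.
\end{proof}

\begin{cor}\label{c:main}
Matching over two atoms is undecidable. More precisely, for instances of
order six with right-hand side
$\lambda c^{\iota\to o}d^{\iota}b^{\iota}.\,c\,d$, the existence of a
solution and the existence of a pure solution are both
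$\Sigma^0_1$-complete.
\end{cor}

\begin{proof}
Hardness follows from Theorems~\ref{t:tables} and~\ref{t:main}. Both
problems are recursively enumerable, since conversion is decidable.
\end{proof}

The following example shows why the construction does not conflict with
Theorem~\ref{t:stirling}.

\begin{exa}\label{e:cheat}
Identify $o$ and $\iota$. Let $\bar Y$ consist of $N$ copies of
$\lambda e_0e_1.e$, and put
\[
X:=\lambda x_0\dots x_m\,\bar z\,k.\;
k\,\bigl(\lambda e.\;x_0\,\bar Y\,\bar Y\,
(\lambda\bar z'k'.\,k'\,\skp)\,(\lambda r.\,r\,e)\bigr).
\]
In every test, the first query made by the operator jumps to $e$, so the
command passed to $k$ is $\skp$. With the operators $g_i^\sharp$, it is
$\win$. Thus $X$ is a solution, whatever $\Theta$ is. With two atoms this
term is ill-typed: $x_0$ returns at type $o$, and so cannot be called under
the binder $\lambda e$.
\end{exa}

\section{Variants of the problem}\label{s:variants}

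\subsection{Disallowing abstractions on the right-hand side}

The unknown has no direct access to $c$ and $d$, because they are bound in
the equation. This is inessential. Take distinct constants
\[
\mathsf f:o\to o\to o,\qquad
\mathsf c_1,\mathsf c_2:\iota\to o,\qquad
\mathsf d_1,\mathsf d_2,\mathsf b:\iota .
\]

\begin{prop}\label{p:ground}
It is undecidable, given $t$, whether some closed term $X$, possibly
containing all these constants, satisfies
\[
\mathsf f\,(t\,X\,\mathsf c_1\,\mathsf d_1\,\mathsf b)\,
           (t\,X\,\mathsf c_2\,\mathsf d_2\,\mathsf b)
=\mathsf f\,(\mathsf c_1\,\mathsf d_1)\,(\mathsf c_2\,\mathsf d_2).
\]
\end{prop}

\begin{proof}
We show that this equation has the same solutions as $t\,X=u$. A solution of
the latter clearly satisfies it. Conversely, let $X$ satisfy it, and let $M$
be the long normal form of $t\,X\,c\,d\,b$. Substituting constants for
variables preserves long normal forms. So for $i=1,2$, the substitution of
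$\mathsf c_i,\mathsf d_i,\mathsf b$ for $c,d,b$ turns $M$ syntactically into
$\mathsf c_i\,\mathsf d_i$. The head of $M$ therefore belongs to
$\{c,\mathsf c_1\}\cap\{c,\mathsf c_2\}$, and its argument to
$\{d,\mathsf d_1\}\cap\{d,\mathsf d_2\}$. Hence $M$ is $c\,d$.
\end{proof}

\subsection{Disallowing changes of atom}\label{s:homog}

Call a long normal form \emph{homogeneous} if all its subterms of atomic
type have the same type. The term $\lambda c\,d\,b.\,c\,d$ has just two
subterms of atomic type, $c\,d:o$ and $d:\iota$, and it is not homogeneous.

\begin{prop}\label{p:homog}
Over any number of atoms, the existence of a solution is decidable for
instances whose right-hand side has a homogeneous long normal form.
\end{prop}

\begin{proof}
Let the instance be $t:A\to A'$ and $u:A'$, where $u$ is in long normal form
and its subterms of atomic type have type $o$. Call a type, or a term of
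that type, \emph{active} if its target is $o$. Both $t$ and $u$ are active.

For an active type $B$, let $|B|$ be obtained by deleting the inactive
argument types and translating the others recursively. It is a type over the
single atom $o$. For an active term $M:B$, define $|M|:|B|$ as follows.
Variables and constants are kept, with their types translated. Put
$|\lambda x.M|=\lambda x.|M|$ if $x$ is active, and $|\lambda x.M|=|M|$
otherwise. Put $|M\,M'|=|M|\,|M'|$ if $M'$ is active, and $|M\,M'|=|M|$
otherwise. By induction on $M$, the term $|M[M'/x]|$ is $|M|[\,|M'|/x]$ if
$x$ is active, and $|M|$ otherwise. Hence the translation preserves
conversion. It also maps long normal forms to long normal forms.

We claim that a long normal form $M:A'$ with $|M|=|u|$ is $u$ itself. This
is shown by induction on $u$, allowing free variables. Since $M$ and $u$
have the same type, they start with the same abstractions. Their heads are
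active, so they are kept by the translation and must coincide. By
homogeneity all the arguments of this head are active, and the induction
hypothesis applies to each of them. Consequently
\[
t\,X=u\quad\text{if and only if}\quad |t\,X|=|u| .
\]

If $A$ is inactive, the right-hand condition is $|t|=|u|$. It is decidable,
and $A$ is inhabited by a constant. If $A$ is active, the condition is
$|t|\,|X|=|u|$, so a solution gives a solution of the one-atom instance
$(|t|,|u|)$. Conversely, take a solution $Z$ of that instance. Since $t$ and
$u$ are pure, we may assume that $Z$ is a long normal form whose constants
all have type $o$. Insert in $Z$ a vacuous abstraction for each deleted
binder, and a constant for each deleted argument. This gives a closed term
$X:A$ with $|X|=Z$. We conclude by Theorem~\ref{t:stirling}.
\end{proof}

\section{Conclusion}\label{s:concl}

We have shown that matching modulo $\beta\eta$ is undecidable in the simply
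typed $\lambda$-calculus with two atoms. With a second atom, an equation can
force its unknown to treat finite data abstractly, and can then express an
inhabitation problem for idempotent intersection types. The following table
summarizes the situation when solutions may contain constants.

\begin{center}
\medskip
\begin{tabular}{lll}
Atoms & Right-hand side & Matching\\ \hline
one & arbitrary & decidable (Theorem~\ref{t:stirling})\\
any number & homogeneous & decidable (Proposition~\ref{p:homog})\\
two & $\lambda c\,d\,b.\,c\,d$ & undecidable (Corollary~\ref{c:main})
\end{tabular}
\medskip
\end{center}

Thus neither the second atom nor the change of atom can be dispensed with.
We do not know whether the order can be lowered. Our unknown has order six
because a body returns a command to its caller through a continuation of
type $(\iota\to\iota)\to o$. Order four is decidable~\cite{Pad00}, and we
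leave open the case of order five over several atoms.

\end{document}
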